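\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\FF}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Hadwiger's classification theorem in space forms\\ of arbitrary signature}
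\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the measurable isometry-invariant valuations on polytopes with
nondegenerate faces in the space forms of every signature and curvature.
In the Riemannian case they are the combinations of intrinsic volumes. For
indefinite metrics there are also real-valued Dehn invariants, governed by a
free associative algebra with one generator for each pair of odd positive
integers. We deduce that the continuous invariant valuations on convex bodies
in an indefinite space form, such as de Sitter or anti-de Sitter space, form a
space of dimension four. The proof combines signed flag decompositions with
measurable group cohomology.
\end{abstract}

\section{Introduction}
By Hadwiger's theorem~\cite{Had}, the intrinsic volumes span the continuous
isometry-invariant valuations on Euclidean convex bodies. The same is now
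known on the sphere~\cite{Kn2,WW,Lotz} and in hyperbolic space~\cite{Kn3}, and
in Euclidean space it is enough to assume measurability on
polytopes~\cite{Kn1}. These three geometries are the Riemannian members of the
family of space forms, which also contains Minkowski, de Sitter and anti-de
Sitter space. For indefinite metrics, classifications are known for convex
bodies in flat space~\cite{AF,BF} and for generalized valuations, which are
given by differential forms with distributional coefficients~\cite{BFS}.

In this paper we solve the classification problem in every signature and
curvature, both for polytopes and for convex bodies. Let $X$ be the flat space,
pseudosphere or pseudohyperbolic space of signature $(p,q)$ and dimension
$d=p+q\ge1$. Invariance always refers to the full isometry group. A polytope or
polyhedral cone is \emph{nondegenerate} if the metric is nondegenerate on each
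of its faces. Every face $F$ of such a polytope $P$ has a signature, and
projecting the tangent cone of $P$ at $F$ to the normal space of $F$ gives a
pointed nondegenerate cone $P/F$.

If a nondegenerate cone $C$ spans a space $W$ with quadratic form $Q$, its
\emph{complex solid angle} is
\begin{equation}\label{eq:Omega}
 \Omega(C)=\lim_{\eps\downarrow0}
 \frac{\int_C e^{-\eps|x|^2-iQ(x)}\,dx}{\int_W e^{-\eps|x|^2-iQ(x)}\,dx},
\end{equation}
where $|\cdot|$ is any Euclidean norm. Define $h$ on pointed nondegenerate
cones recursively by
\begin{equation}\label{eq:h}
 \overline{\Omega(C)}=\sum_{F\text{ face of }C}\Omega(F)\,h(C/F).
\end{equation}
Put $\eta=\im h$ and $\gamma(C)=\re\Omega(C^\circ)$, where $C^\circ$ is the
polar cone with respect to $Q$. For signatures $s,t_1,\dots,t_r$, with
$r\ge0$, set
\begin{equation}\label{eq:V}
 V_{s;t_1,\dots,t_r}(P)=\sum_{F_0\subset\dots\subset F_r}
 \vol(F_0)\,\eta(F_1/F_0)\cdots\eta(F_r/F_{r-1})\,\gamma(P/F_r).
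\end{equation}
The sum runs over the chains of faces of $P$ in which $F_0$ has signature $s$
and $F_i/F_{i-1}$ has signature $t_i$. We call a signature \emph{odd} if both
of its entries are odd.

\begin{theorem}[Hadwiger theorem for polytopes]\label{thm:main}
The measurable invariant real valuations on nondegenerate polytopes in $X$
have a basis consisting of the Euler characteristic and the valuations
$V_{s;t_1,\dots,t_r}$ with
\[
 s\ne(0,0),\qquad r\ge0,\qquad t_1,\dots,t_r\text{ odd},\qquad
 s+t_1+\dots+t_r\le(p,q).
\]
\end{theorem}

For $q=0$ no odd signature is available, and the basis consists of the
intrinsic volumes. For $q=1$ the space has dimension
$2d+\lfloor(d-1)^2/4\rfloor$, and in general its dimension is at least
exponential in $\min(p,q)$. By comparison, the invariant generalized valuations
on an indefinite space form have dimension $2d$~\cite{BF,BFS}. The first
additional valuation occurs in signature $(2,1)$. It is a multiple of the sum
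of length times dihedral rapidity over the spacelike edges. This is a Dehn
invariant, but it is real analytic on nondegenerate tetrahedra, because a
rapidity need not be reduced modulo $\pi$.

For an indefinite metric, few of these valuations extend continuously to
convex bodies. Let $A_+(K)$ and $A_-(K)$ be the areas of the parts of
$\partial K$ on which the normal has positive and negative square,
respectively. A body of dimension $d-1$ is counted twice.

\begin{theorem}[Hadwiger theorem for convex bodies]\label{thm:bodies}
Let $p,q\ge1$. The continuous invariant real valuations on convex bodies in
$X$ have the basis $\chi$, $A_+$, $A_-$, $\vol$.
\end{theorem}

Both results rest on a classification for cones. Let $\RR_t$ be the space of
measurable $\OO(t)$-invariant valuations on nondegenerate cones in $\R^t$ that
vanish on lower-dimensional cones and on cones containing a line. We call its
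elements \emph{reduced angles}. The sum $\RR=\bigoplus_t\RR_t$ is an algebra
under the product $(\rho*\rho')(C)=\sum_F\rho(F)\rho'(C/F)$, and $\eta$
defines an element $\eta_t$ of each $\RR_t$.

\begin{theorem}\label{thm:cones}
The algebra $\RR$ is the free associative algebra on the elements $\eta_t$
with $t$ odd. The measurable $\OO(p,q)$-invariant real valuations on
nondegenerate cones in $\R^{p,q}$ have a basis given by~\eqref{eq:V} with
$\re\Omega(F_0)$ in place of $\vol(F_0)$. Here $s$ is arbitrary, the $t_i$ are
odd, and $s+t_1+\dots+t_r\le(p,q)$.
\end{theorem}

Our starting point is the proof of the spherical Hadwiger theorem by
Lotz~\cite{Lotz}. He writes a reduced angle as a signed sum over the flags of a
simplicial cone, and shows that each term vanishes on average over an apex. An
indefinite orthogonal group has no invariant probability measure, and by
Theorem~\ref{thm:cones} the vanishing itself fails. We keep the signed
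decomposition, in the form
\begin{equation}\label{eq:intro-flag}
 \mu[x_0,\dots,x_d]=\sum_{\pi}\sgn(\pi)\,
 f\bigl(\langle x_{\pi(0)}\rangle\subset\langle x_{\pi(0)},x_{\pi(1)}\rangle
 \subset\cdots\bigr).
\end{equation}
The measurable flag function $f$ is unique up to functions of partial flags.
Invariance of $\mu$ then becomes a question about the cohomology of the
stabilizers of flags with coefficients in the determinant character. For
$\OO(a,b)$ this cohomology vanishes below degree $a+b-1$, and it also vanishes
in that degree unless $(a,b)$ is odd. This bounds the dimension of $\RR_t$. A
version of the argument with differential forms along the faces describes the
simple valuations on $X$ in terms of $\RR$. Applied to pseudospheres, that
description shows that the bound is attained.

\paragraph{Relation to previous work and historical remarks.}
In the Riemannian case Theorem~\ref{thm:main} recovers, for the full isometry
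group, the results of~\cite{Had,Kn1,Kn2,Kn3,WW,Lotz}. Those results hold
already for orientation-preserving isometries, which we do not consider. For
flat $X$, Theorem~\ref{thm:bodies} is due to Alesker and Faifman~\cite{AF} in
Lorentzian signature and to Bernig and Faifman~\cite{BF} in general. The
invariant generalized valuations on all isotropic space forms were classified
by Bernig, Faifman and Solanes~\cite{BFS}. To our knowledge, the indefinite
cases of Theorems~\ref{thm:main} and~\ref{thm:cones} and the curved cases of
Theorem~\ref{thm:bodies} are new. The idea of testing continuity near the light
cone comes from~\cite{AF}. We implement it by adding up many small caps, a
device familiar from work on affine surface area~\cite{LR}.

Signed flag decompositions go back to Schl\"afli~\cite{Schl}. Complexes of
flags, and the homology of orthogonal groups as discrete groups, are standard
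tools in scissors congruence~\cite{Dup,Cat}, and the product $*$ is dual to the
Dehn coproduct of Sah~\cite{Sah}. Monod used measurable versions of the
Solomon--Tits theorem~\cite{Mon1} and spectral sequences of measurable
functions on flag manifolds~\cite{Mon2} to study semisimple groups. Complex
angles are familiar in Lorentzian geometry~\cite{Sor}. The comparison of
$\Omega$ with its conjugate in~\eqref{eq:h} is modelled on the real periods in
Goncharov's work on volumes of simplices~\cite{Gon}.

\paragraph{Organization.}
Section~\ref{sec:val} constructs the valuations and reduces
Theorems~\ref{thm:main} and~\ref{thm:cones} to two statements about simple
valuations. Section~\ref{sec:flags} develops the flag
formula~\eqref{eq:intro-flag}, and Section~\ref{sec:coh} uses it to prove those
statements. Section~\ref{sec:bodies} proves Theorem~\ref{thm:bodies}.

\paragraph{Notation.}
A signature is a pair $s=(s_+,s_-)$ of nonnegative integers. Signatures are
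added and compared entrywise, and $|s|=s_++s_-$. We write $\R^s$ for the
quadratic space of signature $s$ and $\OO(s)$ for its orthogonal group. The
positive hull is denoted by $\pos$, the projective span by
$\langle\,\cdot\,\rangle$, and the space of smooth $j$-forms on $Y$ by
$\FF^j(Y)$. For a manifold $Z$, the space $L^0(Z;E)$ consists of the Borel maps
$Z\to E$ modulo Lebesgue null sets, with the topology of local convergence in
measure.

\section{Polytopes, cones and valuations}\label{sec:val}
Put $\sigma=(p,q)$. We realize $X$ as a hypersurface in $V=\R^{d+1}$, with a
linear isometry group $G$. In the flat case $X=\{1\}\times\R^\sigma$ and
$G=\OO(\sigma)\ltimes\R^\sigma$. Otherwise $X$ is $\{Q=1\}\subset\R^{p+1,q}$ or
$\{Q=-1\}\subset\R^{p,q+1}$, and $G=\OO(V)$. If $X$ has two sheets we keep
both, which does not affect the classification. An orientation of $V$ orients
$X$, and $g\in G$ multiplies this orientation by $\det g$.

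A \emph{flat} is a nonempty intersection of $X$ with a linear subspace. A
nondegenerate flat $Y$ of signature $s$ is a space of the same kind as $X$,
with group $G_Y$. Its normal space $N_Y$ has signature $\sigma-s$, and its
stabilizer is $G_Y\times\OO(N_Y)$. By Witt's theorem, the chains of
nondegenerate flats with prescribed signatures form a single $G$-orbit. These
orbits are open, and their union has full measure among all chains. The same
holds for chains of subspaces of a quadratic space.

A \emph{convex body} is a nonempty compact set $K\subset X$ for which
$\R_{\ge0}K$ is a pointed convex cone. It is a \emph{polytope} if this cone is
polyhedral. A \emph{chart} is a central projection to an affine hyperplane of
$V$. Charts preserve flats and convexity.

\subsection{Valuations and subdivisions}
A valuation on convex bodies satisfies
$\mu(K\cup L)+\mu(K\cap L)=\mu(K)+\mu(L)$ whenever $K\cup L$ is a convex body.
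By the theorems of Volland and Groemer~\cite[Section~6.2]{Sch}, it then
satisfies
\begin{equation}\label{eq:valuation}
 \sum_i c_i\one_{P_i}=0\quad\Longrightarrow\quad\sum_i c_i\mu(P_i)=0
\end{equation}
for polytopes $P_i$ and real $c_i$. This applies to curved $X$ too, since the
inclusion--exclusion formula for a polytope can be checked in one chart.

Nondegenerate polytopes are not closed under intersection, so we
take~\eqref{eq:valuation} as the definition of a \emph{valuation} on
nondegenerate polytopes or cones. It is \emph{simple} if it vanishes on those
that are not full-dimensional. It is \emph{measurable} if its restriction to
simplices, or simplicial cones, of each dimension is a Borel function of the
vertices or generators.

\begin{lemma}\label{lem:generic}
Let $Y_0\subset\dots\subset Y_k$ be nondegenerate flats with $\dim Y_i=i$. For
almost every $(x_0,\dots,x_k)\in\prod_iY_i$, the $x_i$ are linearly independent
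and every nonempty subset of them spans a nondegenerate flat. Every
nondegenerate polytope has triangulations by arbitrarily small nondegenerate
simplices. The first statement also holds for subspaces of a quadratic space,
and every nondegenerate cone has a subdivision into nondegenerate simplicial
cones.
\end{lemma}

\begin{proof}
Each condition asks that a Gram determinant be nonzero, so it suffices to
satisfy each one for a single choice of vectors. For subspaces, and hence for
curved $X$, take an orthogonal basis adapted to the chain. For flat $X$, take
such a basis $e_1,\dots,e_k$ with origin $Y_0$. Place the first point of the
subset at the origin and every other $x_i$ at $e_i$.

A barycentric subdivision with generically perturbed barycentres is therefore
nondegenerate, and it can be iterated. For a cone that is not pointed, first
split its lineality space into the orthants of an orthogonal basis.
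\end{proof}

\begin{lemma}\label{lem:ae}
If $\mu$ is a simple valuation and $\sum_ic_i\one_{P_i}=0$ almost everywhere,
then $\sum_ic_i\mu(P_i)=0$.
\end{lemma}

\begin{proof}
We may assume that all $P_i$ are full-dimensional. Let $\theta_P(x)$ be the
Lebesgue density of the cone $\R_{\ge0}P$ at $x$, for some Euclidean structure.
Then $\sum_ic_i\theta_{P_i}=0$ everywhere. Since $\theta_P$ is constant on the
relative interior of each face, $\theta_P-\one_P$ is a linear combination of
indicators of proper faces. Now apply~\eqref{eq:valuation}.
\end{proof}

Let $\mu$ be a measurable invariant simple valuation on a flat of signature
$s\neq0$, or on a quadratic space of any signature $s$. Let $w$ be a measurable
invariant valuation on nondegenerate cones in $\R^{\sigma-s}$ that vanishes on
cones containing a line. For polytopes in $X$, or cones in $\R^\sigma$, define
\[
 (\mu*w)(P)=\sum_{F\text{ face of signature }s}\mu(F)\,w(P/F).
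\]

\begin{lemma}\label{lem:product}
The function $\mu*w$ is a measurable invariant valuation, and it is simple if
$w$ is. The product is associative, and it makes $\RR$ a graded algebra with
$\RR_0=\R$.
\end{lemma}

\begin{proof}
Suppose that $\sum_ic_i\one_{P_i}=0$, and fix a flat $Y$ of signature $s$. For
$y\in Y$ outside finitely many proper subflats, the tangent cone at $y$ of each
$P_i$ containing $y$ has the form $T_yY\oplus C_i(y)$, where $C_i(y)\subset N_Y$
is nondegenerate. Moreover $\sum_ic_i\one_{C_i(y)}=0$. The cone $C_i(y)$ is
pointed exactly when $y$ lies in a face $F_i$ of $P_i$ that spans $Y$, and then
it equals $P_i/F_i$. Applying $w$ gives
$\sum_ic_iw(P_i/F_i)\one_{F_i}=0$ almost everywhere on $Y$. Apply
Lemma~\ref{lem:ae} to $\mu$ and sum over $Y$ to obtain~\eqref{eq:valuation}.

The faces of $P/F$ are the cones $F'/F$, and $(P/F)/(F'/F)=P/F'$. This gives
associativity. If a cone contains a line then so do all its faces, so $\RR$ is
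closed under the product. The other assertions follow from the definition.
\end{proof}

\subsection{The complex solid angle}
\begin{lemma}\label{lem:Omega}
The limit~\eqref{eq:Omega} exists and is real analytic on nondegenerate
simplicial cones. Extended by zero to lower-dimensional cones, it is an
invariant simple valuation $\Omega_t$ on nondegenerate cones in $\R^t$. It
satisfies $\Omega(L\oplus C)=\Omega(C)$ for orthogonal sums with a
nondegenerate subspace $L$. For a full-dimensional nondegenerate polytope $P$
in $\{Q=1\}\subset\R^t$,
\begin{equation}\label{eq:Omega-vol}
 \Omega_t(\pos P)=(-i)^{t_-}\vol(P)/\vol(\mathbb S^{|t|-1}).
\end{equation}
\end{lemma}

\begin{proof}
Let $n=|t|$, and let $\mathfrak H$ be the convex open set of complex symmetric
$n\times n$ matrices with positive definite real part. For $A\in\mathfrak H$,
let $\Phi_n(A)$ be the quotient of the integrals of $e^{-x^TAx}$ over the
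positive orthant and over $\R^n$. This function is holomorphic, with
$\Phi_0=1$ and $\Phi_1=1/2$. Put $B=A^{-1}$, and let $A^{jk}$ be $A$ without
rows and columns $j,k$. Schl\"afli's differential formula~\cite{Schl}, in the
Gaussian form of Plackett~\cite{Pla}, states that for real $A$
\[
 d\Phi_n(A)=\sum_{j<k}\Phi_{n-2}(A^{jk})\,
 \frac{dB_{jk}-\tfrac12B_{jk}\,d\log(B_{jj}B_{kk})}
      {2\pi\sqrt{B_{jj}B_{kk}-B_{jk}^2}}.
\]
By analytic continuation this holds on $\mathfrak H$.

Let $A_0$ be $i$ times the Gram matrix of a nondegenerate simplicial cone. All
principal minors of $A_0$ are nonzero, and hence so are those of $A_0^{-1}$. A
small ball around $A_0$ meets $\mathfrak H$ in a nonempty convex set. By
induction on $n$, the right-hand side extends to a holomorphic form on this
ball. The extension is closed, so $\Phi_n$ extends as well.

Thus the limit exists and is analytic on simplicial cones, and it does not
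depend on how $iQ$ is approached within $\mathfrak H$. By
Lemma~\ref{lem:generic} it exists for all nondegenerate cones. Additivity,
invariance and the formula for $L\oplus C$ pass to the limit. Finally, in polar
coordinates the numerator in~\eqref{eq:Omega} for $\pos P$ tends to
$\frac12\Gamma(n/2)e^{-i\pi n/4}\vol(P)$. The denominator tends to
$\pi^{n/2}e^{-i\pi(t_+-t_-)/4}$, which gives~\eqref{eq:Omega-vol}.
\end{proof}

Set $h_0=1$ and, for $t\ne0$,
\begin{equation}\label{eq:h-rec}
 h_t=\overline{\Omega_t}-\sum_{0\ne u\le t}\Omega_u*h_{t-u}.
\end{equation}
On pointed cones this is the recursion~\eqref{eq:h}.

\begin{lemma}\label{lem:h}
The real and imaginary parts of $h_t$ belong to $\RR_t$.
\end{lemma}

\begin{proof}
By induction and Lemma~\ref{lem:product}, $h_t$ is a measurable invariant simple
valuation. Let $L\oplus C$ be full-dimensional, with $L\ne0$ a subspace and $C$
pointed. Its faces are the cones $L\oplus F$, where $F$ is a face of $C$. The
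sum in~\eqref{eq:h-rec} therefore takes the value
$\sum_F\Omega(F)h(C/F)=\overline{\Omega(C)}=\overline{\Omega(L\oplus C)}$.
\end{proof}

Polarity preserves nondegeneracy and is linear on indicator
functions~\cite[Section~IV.1]{Bar}. Hence
$\gamma_t(C)=\re\Omega_t(C^\circ)$ is a valuation on nondegenerate cones in
$\R^t$. It vanishes on cones containing a line, and $\gamma_t(\{0\})=1$.
Writing $\vol_s$ for the volume on a flat of signature $s$, we obtain
\[
 V_{s;t_1,\dots,t_r}=\vol_s*\eta_{t_1}*\dots*\eta_{t_r}*\gamma_{\sigma-s-t_1-\dots-t_r}.
\]
By Lemma~\ref{lem:product}, this is a measurable invariant valuation.

\subsection{Reduction to simple valuations}
The next two results are proved in Section~\ref{sec:coh}.

\begin{proposition}\label{prop:bound}
The dimension of $\RR_t$ is at most the number of finite sequences of odd
signatures with sum $t$. In particular, $\RR_t=0$ if $|t|$ is odd.
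\end{proposition}

\begin{theorem}\label{thm:simple}
Every measurable invariant simple valuation on nondegenerate polytopes in $X$
can be written as
\[
 \mu=\sum_{0\ne s\le\sigma}\vol_s*\rho_s
\]
with uniquely determined $\rho_s\in\RR_{\sigma-s}$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:cones} assuming
Proposition~\ref{prop:bound} and Theorem~\ref{thm:simple}]
We first show that $\RR$ is free. If $t_+\ge1$ and $|t|\geq 2$, then the
pseudosphere $\{Q=1\}\subset\R^t$ has signature $t'=t-(1,0)$. A reduced angle
$\rho\in\RR_t$ defines a simple valuation $\rho^\flat(P)=\rho(\pos P)$ on it,
and $(\rho*\rho')^\flat=\rho^\flat*\rho'$.

Let $t$ be odd, and evaluate~\eqref{eq:h-rec} on $\pos P$. Only terms with
$u_+\ge1$ contribute, and the term $u=(1,0)$ vanishes because $|t-u|$ is odd.
Since $t_-$ is odd, \eqref{eq:Omega-vol} gives
\begin{equation}\label{eq:triangular}
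 \eta_t^\flat\in c_t\vol_{t'}+\sum_{0<|s|<|t'|}\vol_s*\RR_{t'-s},
 \qquad c_t\ne0.
\end{equation}

Suppose that $\sum_{t\text{ odd}}\eta_t*\rho_t=0$ in $\RR_v$, with some
$\rho_t\ne0$. Choose such a $t$ with $|t|$ maximal, and restrict the relation
to the pseudosphere in $\R^v$. By~\eqref{eq:triangular}, the coefficient of
$\vol_{t'}$ in the restricted relation is $c_t\rho_t$. This contradicts the
uniqueness in Theorem~\ref{thm:simple}. By induction on $|v|$, the words
$\eta_{t_1}*\dots*\eta_{t_r}$ with odd $t_i$ are linearly independent. By
Proposition~\ref{prop:bound} they form a basis of $\RR$.

Next let $\mu$ be a measurable invariant valuation on nondegenerate polytopes.
After subtracting a multiple of $\chi$, it vanishes on points. Suppose that it
vanishes in dimensions below $k\ge1$. Its restriction $\mu_u$ to a flat of
signature $u$, with $|u|=k$, is then simple. On polytopes of dimension at most
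$k$, the valuation $\mu_u*\gamma_{\sigma-u}$ equals $\mu_u$ if the polytope has
signature $u$ and is zero otherwise. Hence
$\mu-\sum_{|u|=k}\mu_u*\gamma_{\sigma-u}$ vanishes in dimensions up to $k$, and
no other choice of simple valuations $\mu_u$ achieves this. Induction on $k$,
Theorem~\ref{thm:simple} and the basis of $\RR$ now give
Theorem~\ref{thm:main}.

The same induction, started at $k=0$, reduces the statement about cones to
simple valuations. Let $\mu$ be simple, and suppose that it vanishes on cones
whose lineality space has dimension greater than $k$. For a subspace $L$ of
signature $s$, with $|s|=k$, the formula $\rho_s(C)=\mu(L\oplus C)$ defines a
reduced angle on $L^\perp$. These are the unique reduced angles for which
$\mu-\sum_{|s|=k}\re\Omega_s*\rho_s$ also vanishes when the lineality space has
dimension $k$. Descending induction on $k$ completes the proof.
\end{proof}

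\section{Signed flag decompositions}\label{sec:flags}
In this section $U$ is either a real projective space of dimension $d\geq0$ or
a nonempty convex open subset of an affine chart of it. By a flat we now mean a
projective subspace that meets $U$. This covers the convex open subsets of the
charts of $X$.

\subsection{Measurable flag functions}
An \emph{$r$-flag} is a chain of flats $Y_0\subsetneq\dots\subsetneq Y_r$ in
which $Y_r$ is the whole space. For a separable Fr\'echet space $E$, let
$C^r(U;E)$ be the $L^0$ space of $E$-valued functions on $r$-flags,
$0\le r\le d$. We omit $E$ when $E=\R$. Define
\begin{equation}\label{eq:delta}
 (\delta f)(Y_0,\dots,Y_{r+1})
 =\sum_{i=0}^{r}(-1)^if(Y_0,\dots,Y_{i-1},Y_{i+1},\dots,Y_{r+1}).
\end{equation}
For $f\in C^d(U;E)$, let $\hat f\in L^0(U^{d+1};E)$ be the alternating sum on
the right of~\eqref{eq:intro-flag}. The following is a measurable form of the
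Solomon--Tits theorem.

\begin{lemma}\label{lem:tits}
The complex $C^\bullet(U;E)$ has no cohomology in degrees below $d$. An element
$f\in C^d(U;E)$ is a coboundary if and only if $\hat f=0$.
\end{lemma}

\begin{proof}
We use the simplicial chain complex of the poset of flats, in which chains with
repetitions are zero. If functions on flags are extended by zero to chains
that do not end in the whole space, then $\delta$ is dual to the boundary
$\partial$.

Fix a flag and mark a point $x(Y)\in Y\cap U$ in each of its members, outside
the preceding member. For a subchain $\tau=(Z_0,\dots,Z_j)$ with marked points
$x_0,\dots,x_j$, put
\[
 T\tau=\sum_\pi\sgn(\pi)\bigl(\langle x_{\pi(0)}\rangle,
 \langle x_{\pi(0)},x_{\pi(1)}\rangle,\dots,\langle x_0,\dots,x_j\rangle\bigr).
\]
This is a barycentric subdivision, so $T$ commutes with $\partial$. Define
$S\tau$ recursively by appending $Z_j$ to each chain in
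$(-1)^{j+1}(\tau-T\tau-S\partial\tau)$. All flats in this expression lie in
$Z_j$, and induction gives $\partial S+S\partial=1-T$. For an $r$-flag $\tau$
and a Borel function $f$ on $r$-flags we obtain
\begin{equation}\label{eq:homotopy}
 f(\tau)-f(T\tau)=(\delta f)(S\tau)+f(S\partial\tau).
\end{equation}

We choose the marked points at random. Take a Borel map
$(c,Y)\mapsto x(c,Y)\in Y\cap U$ that sends the uniform measure on $[0,1]$ to a
measure equivalent to Lebesgue measure on $Y\cap U$. For
$c=(c_0,\dots,c_d)\in[0,1]^{d+1}$, mark $x_c(Y)=x(c_{\dim Y},Y)$. Every flag
that occurs in $T\tau$ or $S\tau$ depends on the marked flag through a smooth,
projectively equivariant map to a homogeneous space. Such a map is a
submersion, so null sets pull back to null sets of pairs $(c,\tau)$. The same
applies to the tuple of marked points of a $d$-flag.

If $r<d$, the marked points do not span the whole space, so $f(T\tau)=0$. If
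$r=d$, then $S\tau=0$ and $f(T\tau)$ is the value of $\hat f$ at the marked
points. Assume that $\delta f=0$ in the first case and that $\hat f=0$ in the
second. By Fubini's theorem there is a $c$ for which~\eqref{eq:homotopy} reads
$f=\delta(f\circ S)$ almost everywhere. Conversely, if $f$ does not depend on
the member of dimension $i<d$, then the terms of $\hat f$ cancel in pairs under
the exchange of $\pi(i)$ and $\pi(i+1)$.
\end{proof}

\subsection{The flag function of a valuation}
Let $\mu$ be a measurable simple valuation on $X$, and let $U$ be a convex open
set in a chart. We write $\mu[x_0,\dots,x_d]$ for the value of $\mu$ on the
simplex with these vertices, multiplied by the sign of its orientation. We use
the same notation when $\mu$ is a reduced angle on a quadratic space $N$ of
dimension $d+1$, and $U=\PP(N)$. Reversing a generator changes the sign of a
reduced angle, since the union of the two cones contains a line. It also
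changes the orientation, so $\mu[\,\cdot\,]$ is a function of points of $U$.

\begin{lemma}\label{lem:flag}
In both cases there is an $f\in C^d(U)$ with $\hat f=\mu[\,\cdot\,]$ almost
everywhere. If $\mu$ is invariant and $\mu[\,\cdot\,]=0$ almost everywhere on
$U^{d+1}$, then $\mu$ vanishes on every nondegenerate simplex in $U$,
respectively on every nondegenerate simplicial cone.
\end{lemma}

\begin{proof}
For each nonempty $J\subset\{0,\dots,d\}$ choose a point $y_J$ of $U$ in
$\langle x_j:j\in J\rangle$. In the conic case, represent it by a vector whose
negative is not in $\pos(x_j:j\in J)$. The oriented indicator functions satisfy
the signed star identity
\[
 [x_0,\dots,x_d]=\sum_{i=0}^d(-1)^{d-i}
 [x_0,\dots,x_{i-1},x_{i+1},\dots,x_d,y_{\{0,\dots,d\}}]
\]
almost everywhere. The choice of sign ensures this for cones, because it puts
all $d+2$ vectors in an open half-space. Iterating the identity on the facets,
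as in~\cite[Section~4]{Lotz}, gives
\begin{equation}\label{eq:decomposition}
 [x_0,\dots,x_d]=\sum_\pi\sgn(\pi)\,
 [y_{\{\pi(0)\}},y_{\{\pi(0),\pi(1)\}},\dots,y_{\{0,\dots,d\}}].
\end{equation}
If the simplex on the left is nondegenerate, then so are those on the right for
almost all choices of the $y_J$, by Lemma~\ref{lem:generic}. In that case
Lemma~\ref{lem:ae} allows us to apply $\mu$.

With $x_c$ as in the previous proof, put
$f_c(Y_0,\dots,Y_d)=\mu[x_c(Y_0),\dots,x_c(Y_d)]$ where this is defined, and
$f_c=0$ elsewhere. For every nondegenerate simplex, $\hat f_c$ agrees with
$\mu[\,\cdot\,]$ for almost every $c$. Fubini's theorem gives the first claim.

For the second, call a $d$-flag \emph{good} if $\mu[\,\cdot\,]$ vanishes almost
everywhere on $\prod_i(Y_i\cap U)$. Almost every flag is good. Let
$\Delta\subset U$ be a nondegenerate simplex. Its flags have open orbits, so
for almost every isometry $g$ near the identity all flags of $g\Delta$ are
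good. By~\eqref{eq:decomposition}, $\mu(\Delta)=\mu(g\Delta)=0$.
\end{proof}

From now on, all actions of isometries on flag functions and on differential
forms are twisted by the character $\det$.

\begin{lemma}\label{lem:dictionary}
Let $N=\R^t$ have dimension $d+1\ge1$. The assignment $\rho\mapsto[f]$, where
$\hat f=\rho[\,\cdot\,]$, is an isomorphism from $\RR_t$ onto the
$\OO(N)$-invariants in $H^d(C^\bullet(\PP(N)))$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:tits} and~\ref{lem:flag}, the map is well defined and
injective. Let $f$ be a Borel function whose class is invariant. For a
full-dimensional cone $C$, let $z(C)$ be the sum of the $d$-flags spanned by its
complete chains of nonzero faces, each with the sign of its orientation. The
coefficient of a flag in $z(C)$ is obtained by taking successive oriented
boundaries along its members. Thus $z(C)$ depends linearly on the class of
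$\one_C$ modulo null sets. It is zero if $C$ contains a line, and coboundaries
vanish on it.

Let $C$ be nondegenerate and $g\in\OO(N)$. The flags of $C$ have open orbits,
and $g^{-1}f-f$ is almost everywhere a coboundary. Hence
$f(z(gkC))=f(z(kC))$ for almost every $k\in\OO(N)$. It follows that
$k\mapsto f(z(kC))$ is almost everywhere equal to a constant $\rho(C)$. By the
properties of $z$, this defines a reduced angle. It is Borel because it can be
computed by integration over $k$.

By Fubini's theorem, there is a $k$ such that $\rho(C)=f(z(kC))$ for almost all
simplicial $C$. Since $\rho(C)=\rho(kC)$, this means that
$\rho[\,\cdot\,]=\hat f$ almost everywhere.
\end{proof}

\section{Invariant flag functions}\label{sec:coh}
\subsection{Measurable cohomology}
For a Lie group $G$ and a Polish $G$-module $M$, let $H^*(G;M)$ be Moore's
cohomology~\cite{Moo}, computed from the cochains $L^0(G^i;M)$. For a closed
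subgroup $L$, let $\Ind_L^GM$ be the module of $L^0$ sections of $G\times_LM$.
We use the following results.
\begin{enumerate}
\item[(H1)] Shapiro's lemma: $H^*(G;\Ind_L^GM)\cong H^*(L;M)$, naturally in
 $M$~\cite[Theorem~6]{Moo}.
\item[(H2)] For a Fr\'echet module, $H^*(G;M)$ can be computed with continuous
 cochains~\cite[Theorem~A]{AM}. For a smooth Fr\'echet module it can be
 computed with smooth cochains~\cite{HM}.
\item[(H3)] If $M$ is finite-dimensional and $G$ has finitely many components,
 $H^*(G;M)$ is the Lie algebra cohomology relative to a maximal compact
 subgroup. It satisfies the K\"unneth formula. It vanishes if a Casimir element
 acts on $M$ by a nonzero scalar~\cite[Chapters~I and~IX]{BW}.
\end{enumerate}
We also need a consequence of (H1) and (H2).
\begin{enumerate}
\item[(H4)] Let $E$ be a finite-dimensional representation of a closed subgroup
 $H\subset L$. The inclusion of the smooth sections of $L\times_HE$ into the
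 $L^0$ sections induces an isomorphism on $H^*(L;\cdot)$, and both sides equal
 $H^*(H;E)$.
\end{enumerate}
Indeed, on homogeneous cochains this is the inclusion
$C^\infty(L^{\bullet+1};E)^H\subset L^0(L^{\bullet+1};E)^H$. Both complexes are
the invariants of resolutions of $E$ by acyclic $H$-modules, since $H$ acts
freely and properly on $L$.

For a bounded complex $K$ of Polish $G$-modules, let $\HH^*(G;K)$ be the total
cohomology of the double complex $L^0(G^i;K^j)$. A continuous homomorphism of
Polish groups has a Borel section over its image. The functors
$L^0(G^i;\cdot)$ and $\Ind$ therefore preserve exactness, and short exact
sequences of complexes give long exact sequences for $\HH^*$. Filtering the
double complex by $j$ gives
\begin{equation}\label{eq:hyper-bound}
 \dim\HH^n(G;K)\le\sum_j\dim H^{n-j}(G;K^j).
\end{equation}
If $K$ ends in degree $n$ and has no cohomology below that degree, filtering by
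$i$ gives
\begin{equation}\label{eq:hyper-inv}
 \HH^n(G;K)=H^n(K)^G.
\end{equation}
For~\eqref{eq:hyper-inv}, note that if the class of $\omega$ is invariant, a
Borel section provides primitives of $g\omega-\omega$ that depend measurably on
$g$. Conversely, a class fixed by almost every $g$ is fixed by all of $G$.

\begin{lemma}\label{lem:cohomology}
Let $t=(a,b)$ and $m=a+b\ge1$. Then $H^i(\OO(t);\det)=0$ for $i<m-1$. The group
$H^{m-1}(\OO(t);\det)$ has dimension at most one, and it is zero unless $t$ is
odd. Moreover, $H^*(\OO(t);\Lambda^j\R^t\otimes\det)=0$ for $0<j<m$.
\end{lemma}

\begin{proof}
The relative cochains of degree $i$ are
$\Hom_{\OO(a)\times\OO(b)}(\Lambda^i(\R^a\otimes\R^b),\det\otimes\det)$. They
vanish if $ab=0$. Otherwise we use the Cauchy formula
\[
 \Lambda^i(\R^a\otimes\R^b)=\bigoplus_{|\lambda|=i}
 S_\lambda\R^a\otimes S_{\lambda'}\R^b,
\]
where $\lambda'$ is the transposed partition. The Schur module $S_\lambda\R^a$
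contains the character $\det$ of $\OO(a)$ exactly when $\lambda$ has $a$ rows,
all of odd length, and then it contains it once; see~\cite{GW} for both facts.
A contributing partition thus has $a$ odd rows and $b$ odd columns. It has at
least $a+b-1$ boxes, with equality only for the hook $(b,1,\dots,1)$. The hook
contributes only if $a$ and $b$ are odd.

The Casimir element of the trace form acts on $\Lambda^j\R^t$ by a nonzero
multiple of $j(m-j)$, which proves the last statement.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bound}]
Let $N=\R^t$ and $m=|t|\ge1$. The open orbits of $r$-flags in $\PP(N)$
correspond to the sequences $(t_0,\dots,t_r)$ of nonzero signatures with sum
$t$, and the stabilizer is $\prod_i\OO(t_i)$. By Lemma~\ref{lem:dictionary},
\eqref{eq:hyper-inv}, \eqref{eq:hyper-bound} and (H1),
\[
 \dim\RR_t\le\sum_r\ \sum_{t_0+\dots+t_r=t}
 \dim H^{m-1-r}\Bigl(\prod_i\OO(t_i);\det\Bigr).
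\]
We have $m-1-r=\sum_i(|t_i|-1)$. By the K\"unneth formula and
Lemma~\ref{lem:cohomology}, each summand is at most one, and it is zero unless
all $t_i$ are odd.
\end{proof}

\subsection{Differential forms along the flats}
The space $X$ need not be convex or contractible. To pass from charts to $X$,
we replace flag functions by differential forms, which admit partitions of
unity.

For an open set $U\subset X$, let $K^{r,j}(U)$ consist of the Borel families
that assign to each flag of flats $Y_0\subsetneq\dots\subsetneq Y_r=X$ a smooth
$j$-form on $Y_0\cap U$. Families that agree for almost every flag are
identified. Define $\delta$ by~\eqref{eq:delta}, restricting each term to
$Y_0$. Let $K^\bullet(U)$ be the total complex with differential
$D=\delta+(-1)^r\mathrm d$. It ends in degree $d$, because
$r+j\le r+\dim Y_0\le d$.

For $\omega\in K^d(U)$ and almost every oriented $d$-simplex $\Delta\subset U$,
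put
\[
 I(\omega)(\Delta)=\sum_{k=0}^d\eps_k
 \sum_{F_k\subset F_{k+1}\subset\dots\subset F_d=\Delta}
 \int_{F_k}\omega(\langle F_k\rangle,\dots,\langle F_d\rangle).
\]
Here $F_i$ is a face of dimension $i$, oriented as part of the boundary of
$F_{i+1}$. The signs satisfy $\eps_{k-1}=-(-1)^{d-k}\eps_k$. We fix $\eps_0$ so
that $I(f)=\hat f$ for a flag function $f$, regarded as a family of constant
$0$-forms.

We have $I\circ D=0$. To see this, consider a component of degree $d-1$ with
$\dim Y_0=k$. Either it is a $(k-1)$-form and the flag has members of all
dimensions from $k$ to $d$, or it is a $k$-form and exactly one of these
dimensions is missing. In the first case its two contributions cancel by
Stokes' theorem. In the second case, the two faces that fill the gap induce
opposite orientations on $F_k$.

We say that two functions of simplices \emph{agree locally} if every point of
$X$ has a neighbourhood in which they agree on almost every simplex.

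\begin{lemma}\label{lem:global}
The complex $K=K^\bullet(X)$ has no cohomology below degree $d$. An element
$\omega\in K^d$ is a coboundary if and only if $I(\omega)$ agrees locally with
zero. For every measurable simple valuation $\mu$ there is an $\omega\in K^d$
such that $I(\omega)$ agrees locally with $\mu[\,\cdot\,]$.
\end{lemma}

\begin{proof}
Let $U$ be convex and open in a chart. Apply the Poincar\'e lemma on
$Y_0\cap U$, with a centre that is a Borel function of $Y_0$. This shows that
$C^\bullet(U)\subset K^\bullet(U)$ induces an isomorphism on cohomology. By
Lemma~\ref{lem:tits}, $K^\bullet(U)$ is exact below degree $d$ and $I$ is
injective on $H^d(K^\bullet(U))$.

The assignments $U\mapsto K^i(U)$ are sheaves, since every open cover has a
countable subcover. We obtain an exact sequence of sheaves
\[
 0\to K^0\to\dots\to K^d\to\mathcal H\to0,
\]
where $\mathcal H$ is the cokernel. The $K^i$ are modules over the smooth
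functions and hence soft. The sequence therefore remains exact on global
sections, which gives the first two claims. The flag functions of $\mu$ from
Lemma~\ref{lem:flag} define local sections of $\mathcal H$. These agree on
overlaps by the local injectivity of $I$. Lifting the resulting global section
to $K^d$ gives the third claim.
\end{proof}

Let $K'\subset K$ be the sum of the components with $j=\dim Y_0\ge1$. A form of
top degree is closed and restricts to zero on smaller flats. Hence $K'$ is a
subcomplex, and it is the direct sum of subcomplexes $K'_s$ indexed by the
signature $s\ne0$ of $Y_0$.

\begin{lemma}\label{lem:acyclic}
We have $\HH^*(G;K/K')=0$.
\end{lemma}

\begin{proof}
The module $K^{r,j}(X)$ is the finite sum of the Polish modules
$\Ind_L^G\FF^j(Y_0)$ over the open orbits of $r$-flags. The stabilizer $L$ is a
product of $G_{Y_0}$ and orthogonal groups, and it acts transitively on $Y_0$.

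Filter $K/K'$ by the degree $j$ of the forms. For $j>0$, only components with
$j<\dim Y_0$ remain. By (H1) and (H4), their cohomology is that of the
stabilizer in $L$ of a point $x\in Y_0$, with coefficients in
$\Lambda^jT_x^*Y_0\otimes\det$. This stabilizer has $\OO(T_xY_0)$ as a direct
factor, so the cohomology vanishes by Lemma~\ref{lem:cohomology} and the
K\"unneth formula.

For $j=0$, filter further by the number of members of the flag that have
positive dimension. The only part of $\delta$ that preserves this number
inserts a flat of dimension zero. The graded pieces are therefore sums of
two-term complexes
\[
 \Ind_L^GC^\infty(Y)\longrightarrow\Ind_L^GL^0(Y;\R),
\]
where $Y$ is the smallest member of positive dimension and the map is the
inclusion. By (H1) and (H4), it induces an isomorphism on cohomology. Thus
$\HH^*$ vanishes on every graded piece.
\end{proof}

\begin{lemma}\label{lem:top}
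The complex $K'_s$ has no cohomology below degree $d$. There is an isomorphism
$\RR_{\sigma-s}\to H^d(K'_s)^G$ that sends $\rho$ to a class $[\omega]$ with
$I(\omega)=(\vol_s*\rho)[\,\cdot\,]$ almost everywhere.
\end{lemma}

\begin{proof}
For $s=\sigma$, the complex is $\FF^d(X)$, and its invariants are the multiples
of the volume form. Otherwise let $Y$ be a flat of signature $s$, and put
$k=|s|$, $N=N_Y$ and $L=G_Y\times\OO(N)$. Flags that begin with $Y$ correspond
to flags in $\PP(N)$. Up to a sign and a shift of degree by $k+1$,
\[
 K'_s=\Ind_L^GC^\bullet\bigl(\PP(N);\FF^k(Y)\bigr).
\]
By Lemma~\ref{lem:tits}, the inner complex has cohomology $M$ in its top degree
only. The module $M$ is Polish, because the coboundaries are the kernel of the
continuous map $f\mapsto\hat f$. Hence $K'_s$ is exact below degree $d$, and
$H^d(K'_s)^G=(\Ind_L^GM)^G=M^L$.

Let $\nu$ be the volume form of $Y$. If $[f]\in M$ is $G_Y$-invariant, then
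almost every value of $\hat f$ is fixed by a countable dense subgroup of $G_Y$.
It is thus a multiple of $\nu$. Choose a continuous linear functional $\ell$
on $\FF^k(Y)$ with $\ell(\nu)=1$. Lemma~\ref{lem:tits} gives
$[f]=[(\ell\circ f)\nu]$. Lemma~\ref{lem:dictionary} now identifies $M^L$ with
$\RR_{\sigma-s}$.

Let $\omega$ represent the class that corresponds to $\rho$. In
$I(\omega)(\Delta)$, the chains that begin with a face $F$ of signature $s$ are
the complete chains of faces of $\Delta/F$. For almost every positively
oriented $\Delta$ they contribute $\pm\vol(F)\rho(\Delta/F)$. The sign depends
only on $s$, and we absorb it into the isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
By Lemmas~\ref{lem:global}--\ref{lem:top} and~\eqref{eq:hyper-inv}, the
inclusion $K'\subset K$ induces an isomorphism
\begin{equation}\label{eq:iso}
 \bigoplus_{0\ne s\le\sigma}\RR_{\sigma-s}\cong H^d(K')^G\longrightarrow H^d(K)^G.
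\end{equation}
Let $\mu$ be a measurable invariant simple valuation, and choose $\omega$ as in
Lemma~\ref{lem:global}. For $g\in G$, the function $I(g\omega-\omega)$ agrees
locally with zero, so the class of $\omega$ is invariant. By~\eqref{eq:iso}
there are reduced angles $\rho_s$ such that $\mu-\sum_s\vol_s*\rho_s$ agrees
locally with zero. By Lemma~\ref{lem:flag}, this difference vanishes on all
nondegenerate simplices in a neighbourhood of each point. By
Lemma~\ref{lem:generic} it vanishes identically.

If $\sum_s\vol_s*\rho_s=0$, then the corresponding class in $H^d(K)$ is zero by
Lemma~\ref{lem:global}. Since~\eqref{eq:iso} is injective, all $\rho_s$ vanish.
\end{proof}

\section{Convex bodies}\label{sec:bodies}
In this section $p,q\ge1$, and $\mu$ is an invariant valuation on convex bodies
in $X$ that is continuous in the Hausdorff topology. For $z\in X$, the
\emph{chart at $z$} is the central projection to $z+T_zX$. The stabilizer of
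$z$ acts linearly in this chart, as $\OO(T_zX)$. We use it to evaluate $\mu$ on
small convex bodies in $T=T_zX\cong\R^\sigma$.

We show that $\mu$ is constant to order $d-2$ on such bodies. A boost turns a
body of size $\eps$ into one of length $1$, width $\eps$ and thickness
$\eps^2$. About $\eps^{2-d}$ copies of it can then be placed on the boundary of
one convex body. Below, $H_P$ is the support function of $P$ on $T^*$, and
$C^*=\{\xi\in T^*:\xi\le0\text{ on }C\}$.

\begin{lemma}\label{lem:caps}
Let $C\subset T$ be a closed convex cone with a nonzero null vector $e$ in its
interior. Let $P'\subset P$ be polytopes in $T$ with $H_P=H_{P'}$ outside
$C^*$. Then
\[
 \mu(\eps P)-\mu(\eps P')=o(\eps^{d-2})\qquad(\eps\downarrow0).
\]
\end{lemma}

\begin{proof}
\emph{A gluing property.} Let $L$ be a convex body with
$P'\subset L\subset P'+C$. Then $H_L=H_{P'}$ on $C^*$, so
$\min(H_L,H_P)=H_{P'}$ and $L\cap P=P'$. We claim that $L\cup P$ is convex.
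Otherwise take $x\in\conv(L\cup P)$ outside $L\cup P$. The convex set
$\{\xi:\xi(x)>H_{P'}(\xi)\}$ is then the union of the nonempty disjoint open
sets $\{\xi(x)>H_L(\xi)\}$ and $\{\xi(x)>H_P(\xi)\}$, which is impossible.
Thus, for bodies inside the chart,
\begin{equation}\label{eq:glue}
 \mu(\conv(L\cup P))-\mu(L)=\mu(P)-\mu(P').
\end{equation}
The same holds after an invertible linear map is applied to $P$, $P'$ and $C$.

\emph{Coordinates.} Fix a point $z_0\in X$. In the chart at $z_0$, write
$\R^\sigma=\R^p\oplus\R^q$, with the usual Euclidean norm, and choose unit
vectors $a\in\R^p$ and $b\in\R^q$. Write points of this chart as
$\xi a+\zeta b+w$, with $w$ orthogonal to $a$ and $b$. The flat $Y=\{w=0\}$ has
signature $(1,1)$.

Fix a small $r>0$. By invariance we may take $z=ra+rb$. One of the null
geodesics of $Y$ through $z$ has direction close to $a-b$. It is the zero set
in $Y$ of an affine function
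\[
 \lambda=1-\alpha\xi-\beta\zeta,\qquad\alpha,\beta>0.
\]
Let $e'\in T_zY$ be tangent to this geodesic. The group $\OO(T)$ is transitive
on nonzero null vectors. We may therefore assume that $e$ is tangent to the
other null geodesic of $Y$ and points into $\{\lambda>0\}$.

Write points of the chart at $z$ as $ue+ve'+y$, with $y\in N_Y$. On a fixed
neighbourhood of $z_0$ that contains the ball of radius $2r$, the coordinate
$v$ is bounded. There $u$ and $|y|$ agree with $\lambda$ and $|w|$,
respectively, up to positive factors that are bounded above and below.

The linear map
\[
 B_\eps(ue+ve'+y)=\eps^2ue+ve'+\eps y
\]
is $\eps$ times an isometry of $T$. Put $P_\eps=B_\eps P$ and
$P'_\eps=B_\eps P'$. These are congruent in $X$ to $\eps P$ and $\eps P'$.
After scaling $P$ and $P'$ by a fixed small factor, we may assume that for
$\eps\le1$ all points of $P_\eps$ lie within $r/2$ of $z$. They satisfy
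\[
 \xi,\zeta\ge r/2,\qquad |w|=O(\eps),\qquad\lambda=O(\eps^2).
\]
Since $e$ is interior to $C$, the set $P'+C$ contains
$\{u\ge c_1(1+|v|+|y|)\}$ for some $c_1$. Hence
\begin{equation}\label{eq:region}
 P'_\eps+B_\eps C\supset\{u\ge c_1(\eps^2+\eps^2|v|+\eps|y|)\}.
\end{equation}

\emph{Separated copies.} Let $g\in\OO(p)\times\OO(q)$, acting as an isometry
that fixes $z_0$, and put $\theta^2=|ga-a|^2+|gb-b|^2$. For
$x=\xi a+\zeta b+w\in P_\eps$,
\[
 \lambda(gx)=\lambda(x)+\tfrac12\alpha\xi|ga-a|^2+\tfrac12\beta\zeta|gb-b|^2
 +O(\eps\theta),\qquad |w(gx)|=O(\theta+\eps).
\]
If $\theta\ge c_2\eps$ for a sufficiently large constant $c_2$, then $u(gx)$ is
at least a fixed positive multiple of $\theta^2$, while $|y(gx)|=O(\theta)$.
After increasing $c_2$, \eqref{eq:region} gives
\begin{equation}\label{eq:separated}
 gP_\eps\subset P'_\eps+B_\eps C.
\end{equation}

The manifold $\mathbb S^{p-1}\times\mathbb S^{q-1}$ has dimension $d-2$. We can
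thus choose $g_1,\dots,g_M$, with $M\ge c_3\eps^{2-d}$ and $c_3>0$, such that
the points $(g_ia,g_ib)$ have mutual distances at least $c_2\eps$. Put
\[
 L_j=\conv\Bigl(\bigcup_{i\le j}g_iP_\eps\cup\bigcup_{i>j}g_iP'_\eps\Bigr),
 \qquad 0\le j\le M.
\]
By~\eqref{eq:separated}, we have
$P'_\eps\subset g_j^{-1}L_{j-1}\subset P'_\eps+B_\eps C$.
Applying~\eqref{eq:glue} for each $j$ and summing, we find
\[
 \mu(L_M)-\mu(L_0)=M\bigl(\mu(\eps P)-\mu(\eps P')\bigr).
\]

The support functions of $P$ and $P'$ agree on covectors that vanish on $e$, so
the two polytopes have the same projection along $e$. The Hausdorff distance
between $P_\eps$ and $P'_\eps$ is therefore $O(\eps^2)$, and so is that between
$L_M$ and $L_0$. All these bodies lie in a fixed closed ball of the chart, and
$\mu$ is uniformly continuous on the convex bodies in that ball. Hence
$\mu(L_M)-\mu(L_0)\to0$, as required.
\end{proof}

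\begin{lemma}\label{lem:decay}
For every polytope $P\subset T$ containing $0$, we have
$\mu(\eps P)-\mu(\{0\})=o(\eps^{d-2})$.
\end{lemma}

\begin{proof}
The null vectors span $T$, so the open half-spaces $\{\xi(e)<0\}$, with $e$
null, cover $T^*\setminus\{0\}$. Choose a simplicial fan on whose cones $H_P$
is linear. Refine it until the closed star of each ray, without the origin,
lies in one of these half-spaces. Expanding in the hat functions of the fan
gives $H_P=f_1+\dots+f_m$, where each $f_i$ is piecewise linear, nonnegative
and supported in one star.

Every piecewise linear homogeneous function is a difference of support
functions of polytopes. Hence there is a polytope $R$ such that each
$H_R+f_1+\dots+f_j$ is the support function of a polytope $R_j$. For any
polytope $S$, Lemma~\ref{lem:caps} applies to the pairs
$R_{j-1}+S\subset R_j+S$. Summing over $j$ gives
\[
 \mu(\eps(P+R+S))-\mu(\eps(R+S))=o(\eps^{d-2}).
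\]
The inversion formula for Minkowski addition~\cite{PK} states that
\[
 \one_K=\sum_{F}(-1)^{\dim F}\one_{K+R+(-F)}
\]
for every polytope $K$, where $F$ runs over the nonempty faces of $R$. Use it
with $K=P$ and with $K=\{0\}$, and apply~\eqref{eq:valuation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bodies}]
We first check that $A_\pm$ are continuous valuations. Let $m_x$ be the matrix
of the metric in a chart. On a hypersurface with Euclidean unit normal $n$, the
density of $A_\pm$ with respect to Euclidean area is
\[
 \bigl(|\det m_x|\,\max(\pm n^Tm_x^{-1}n,0)\bigr)^{1/2}.
\]
Thus $A_\pm(K)$ is the integral of a continuous function of $(x,n)$ against the
support measure $\Theta_{d-1}(K,\cdot)$. This measure is a weakly continuous
valuation~\cite[Section~4.2]{Sch}, which proves the claim. On nondegenerate
polytopes, $A_+$ and $A_-$ are the two valuations $2V_s$ with $|s|=d-1$. By
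Theorem~\ref{thm:main}, $\chi$, $A_+$, $A_-$ and $\vol$ are linearly
independent.

Now expand the restriction of $\mu$ to nondegenerate polytopes in the basis of
Theorem~\ref{thm:main}. Call $|s|$ the degree of $V_{s;t_1,\dots,t_r}$. Let $P$
be a nondegenerate simplex, of any dimension, in the flat space $T$. For small
$\eps$, the simplex $\eps P$ is nondegenerate in $X$. The volume of its
$k$-face $\eps F$ is $\eps^k(\vol(F)+o(1))$. With suitable generators, the Gram
matrices of the cones $\eps F'/\eps F$ converge to those of $F'/F$. By the
continuity in Lemma~\ref{lem:Omega}, a basis valuation of degree $k$ takes the
value $\eps^k(\phi(P)+o(1))$ on $\eps P$, where $\phi$ is the corresponding
basis valuation on $T$.

Suppose that the least positive degree $k$ in the expansion satisfies
$k\le d-2$. Then
\[
 \mu(\eps P)-\mu(\{0\})=\eps^k(\mu_k(P)+o(1)),
\]
where $\mu_k$ is a nontrivial combination of basis valuations on $T$. By
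Theorem~\ref{thm:main} for $T$ and Lemma~\ref{lem:generic}, $\mu_k$ is nonzero
on some nondegenerate simplex. We may translate this simplex so that it
contains $0$, which contradicts Lemma~\ref{lem:decay}.

Only $\chi$ and terms of degree at least $d-1$ remain. These terms have $r=0$,
because $|t|\ge2$ for odd $t$. Hence $\mu$ agrees with a combination of $\chi$,
$A_+$, $A_-$ and $\vol$ on nondegenerate polytopes. Convex hulls of generic
finite sets are nondegenerate, and they are dense among convex bodies. The
theorem follows by continuity.
\end{proof}

\end{document}
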